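# Effective boundedness of Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an effective form of the Borisov–Alexeev–Borisov theorem in every dimension. For an $\epsilon$-lc Fano $n$-fold we bound the anticanonical volume from above and below, the birationality index, the inverse $\alpha$-invariant, the local Cartier indices and the Fano index. The bound is $\lceil 2/\epsilon\rceil^{(3n)^{10n+15}}$. The main new step replaces boundedness of complements by a count of sections on the degeneration attached to a valuation.

## 1. Introduction

We work over $\mathbb C$. A Fano variety is a normal projective variety $X$ with $-K_X$ ample. It is $\epsilon$-lc if all its log discrepancies are at least $\epsilon$, so canonical varieties are $1$-lc. We write $\alpha(X)$ for the infimum of $\operatorname{lct}(X;D)$ over effective $D\sim_{\mathbb Q}-K_X$.

### Known results

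Birkar [B1, B2] proved that $\epsilon$-lc Fano $n$-folds form a bounded family. His proof gives no explicit constants. The main quantitative results on the degree $(-K_X)^n$ are as follows.

* Explicit bounds in all dimensions are known for smooth Fano varieties [KMM] and for toric ones [BB, BKN].
* For canonical threefolds the sharp bound is $72$ (Jiang–Zhang–Zou [JZZ], after Prokhorov and Jiang–Liu–Liu). It is $200/3$ in the non-Gorenstein $\mathbb Q$-factorial case of Picard number one (Li [Li]).
* For canonical fourfolds, Birkar [B3] gave an explicit bound. Bie–Yu [BY] obtained the sharp bound $3528$ in the Gorenstein $\mathbb Q$-factorial case of Picard number one.
* Bie–Du–Yu [BDY] proved $(-K_X)^n\le C_n\epsilon^{-(2^n-n-1)}$, with optimal exponent. Their constant $C_n$ comes from Birkar's theorem and is not explicit.

Explicit lower bounds for the degree are known for surfaces [Bie] and canonical threefolds [CC]. For canonical threefolds there are also explicit birationality bounds [CJ]. To my knowledge, no explicit upper bound was known for the degree of canonical, or even terminal, Fano varieties in any dimension $n\ge5$.

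### New results

**Theorem A.** *Let $n\ge1$ and $0<\epsilon\le1$, and put*
$$\mathsf N=\mathsf N(n,\epsilon)=\lceil 2/\epsilon\rceil^{(3n)^{10n+15}}.$$
*Every $\epsilon$-lc Fano variety $X$ of dimension $n$ satisfies the following.*

1. *$1/\mathsf N\le(-K_X)^n\le \mathsf N$.*
2. *$|-jK_X|$ defines a birational map for every $j\ge\mathsf N$.*
3. *$\alpha(X)\ge1/\mathsf N$.*
4. *Every $\mathbb Q$-Cartier Weil divisor has Cartier index at most $\mathsf N$ at every point.*
5. *If $-K_X\sim_{\mathbb Q}qA$ for a Weil divisor $A$, then $q\le\mathsf N$.*
6. *$-2(n+1)^2(n+2)!\,\mathsf N!\,K_X$ is very ample.*

There is no assumption on the Picard number, the Gorenstein index or $\mathbb Q$-factoriality. Parts (1) and (2) extend to $\epsilon$-lc weak Fano varieties by passing to the anticanonical model. Parts (1) and (6) imply boundedness.

The bound is not sharp, but doubly exponential growth is unavoidable. There are canonical toric Fano $n$-folds of degree greater than $2^{2^{n-1}}$ for $n\geq 2$ [BKN], while Theorem A gives $2^{2^{O(n\log n)}}$.

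Theorem A rests on a threshold estimate for sub-pairs. Write a divisor as $D=D^+-D^-$, with $D^\pm$ effective and without common components.

**Theorem B.** *Let $F$ be a smooth projective variety of dimension $d\ge1$ and $\varphi:F\to\mathbb P^d$ a generically finite morphism. Put*
$$H=\varphi^*\mathcal O(1),\qquad \deg D=D\cdot H^{d-1},\qquad K_F+B_\varphi=\varphi^*K_{\mathbb P^d}.$$
*Let $0<\epsilon\le 1$. Let $B$ be a $\mathbb Q$-divisor with snc support and coefficients at most $1-\epsilon$, such that $-(K_F+B)$ is semiample. Let $V\ge d+2$ be an integer with $H^d\le V$ and $\deg\lceil B^-\rceil\le V$. Then:*

*(a) $\operatorname{lct}(F,B;\Gamma)\ge\epsilon^dV^{-8d^4}$ for every effective $\Gamma\sim_{\mathbb Q}H$.*

*(b) The log discrepancies satisfy $A_B(w)>\epsilon^dV^{-11d^4}A_{B_\varphi}(w)$ for every divisorial valuation $w$.*

This is an explicit counterpart of Birkar's theorem on thresholds of divisors of bounded degree [B2]. Related comparisons, under different hypotheses, were obtained by Jiao [Ji] and in [BDY] by successive projections. Our method is different.

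### Method and credits

Birkar uses complements to make a valuation computing a threshold toroidal on a bounded model. We show directly that it is monomial in functions of explicitly bounded degree (Proposition 2.3). Diophantine approximation then applies as in the toric case [He, BB].

The use of covering families follows [HMX, B1]. Proposition 3.2 is modelled on Viehweg's results on multiplier ideals in families [Vi, Chapter 5]. Apart from classical tools, the only input is Xu–Zhuang's bound on local fundamental groups [XZ]. We do not invoke Birkar's boundedness theorem, complements, or ACC theorems.

### Conventions

Divisors have rational coefficients unless called Weil or integral. Boundaries may have negative coefficients, and we omit the prefix "sub" from klt and lc. A divisorial valuation is a positive rational multiple of some $\operatorname{ord}_E$, and log discrepancies are extended homogeneously.

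We regard $H^0(D)$ as the space of rational functions $f$ with $\operatorname{div}f+D\ge0$. The *polar divisor* of a finite-dimensional space $R\ni1$ of rational functions is the least $M$ with $R\subset H^0(M)$. On a suitable birational model, $R$ generates $\mathcal O(M)$.

For a nonzero rational top form $\theta$, put $A_\theta=A_{-\operatorname{div}\theta}$. Thus $A_\theta(\operatorname{ord}_E)=1+\operatorname{ord}_E\theta$. This function is compatible with generically finite pullback. For a divisor $N$ on a smooth projective variety, put
$$\Omega(N)=\{\theta: A_\theta(w)+w(N)>0\text{ for all divisorial }w\}\cup\{0\}.$$
This space is unchanged by birational pullback and increases with $N$. It equals $H^0(K+\lceil N\rceil)$ when the fractional part of $N$ has snc support.

## 2. Proof of Theorem B

### Two lemmas

**Lemma 2.1.** *Let $\varphi:Y\to Y_0$ be a projective generically finite surjection of smooth varieties. If $D$ is $\varphi$-nef, then $D\le\varphi^*\varphi_*D^+$.*

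*Proof.* Let $Y\to W\to Y_0$ be the Stein factorization. The divisor $\varphi^*\varphi_*D^+-D$ is anti-nef over $W$, and its pushforward to $W$ is effective. Apply the negativity lemma. ∎

**Lemma 2.2.** *Let $Z$ be smooth and projective of dimension $d$, and let $N$ be nef and big with $\Omega(N)\ne0$. Let $M$ be a divisor and $q$ a positive integer. Let $1\in R\subset R'$ be vector spaces with $R\subset H^0(M)$ and $R'\subset H^0(qM)$. If $\mathbb C(R)$ and $\mathbb C(R')$ have the same transcendence degree $r$, then*
$$\dim R'\le(qd)^r\dim\Omega\big(N+(d+1)M\big).$$

*Proof.* Put $h=\dim\Omega(N+(d+1)M)$. Choose general points $z_1,\dots,z_h$ outside the supports of $N$ and $M$. No nonzero form in $\Omega(N+(d+1)M)$ vanishes at all of them.

Near each $z_i$, the functions in $R'$ factor through a submersion onto an $r$-fold. Vanishing to order $qd$ at $z_i$ therefore imposes at most $(qd)^r$ conditions on $R'$. If the lemma fails, some nonzero $g\in R'$ vanishes to order at least $qd$ at every $z_i$.

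Pass to a model on which the polar divisor $M_1$ of $R$ is free and $\operatorname{Supp}N\cup\operatorname{Supp}\operatorname{div}g$ is snc. Then $0\le M_1\le M$. For integers $j\ge0$ put
$$N_j=N-\tfrac1q\operatorname{div}g+jM_1.$$
These divisors are nef and big. By Kawamata–Viehweg vanishing,
$$\dim\Omega(N_j)=\chi(K_Z+\lceil N_0\rceil+jM_1),$$
which is a polynomial in $j$ of degree at most $d$.

This polynomial is nonzero. Indeed, $g$ is algebraic over $\mathbb C(R)$, so there is a nonzero $p\in\mathbb C[R]$ with $p/g$ integral over $\mathbb C[R]$. Both $p$ and $p/g$ have poles only on $\operatorname{Supp}M_1$. Hence $\operatorname{div}p-\frac1q\operatorname{div}g+jM_1\ge0$ for large $j$, and then $p\,\Omega(N)\subset\Omega(N_j)$.

So there is a nonzero $\eta\in\Omega(N_j)$ for some $0\le j\le d$. Since $N_j\le N+(d+1)M$, it lies in $\Omega(N+(d+1)M)$. The defining inequality of $\Omega(N_j)$ for the blow-up of $z_i$ gives
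$$d+\operatorname{mult}_{z_i}\eta>\tfrac1q\operatorname{mult}_{z_i}g\ge d.$$
Thus $\eta$ vanishes at every $z_i$, a contradiction. ∎

### Monomial coordinates of bounded degree

For the rest of this section, assume the hypotheses of Theorem B and put $K=\mathbb C(F)$.

**Proposition 2.3.** *Let $\Gamma\sim_{\mathbb Q}H$ be effective and $0<c<1$. Suppose that $(F,B+c\Gamma)$ is lc with exactly one lc place $E$, and put $v=\operatorname{ord}_E$. Choose affine coordinates $x_1,\dots,x_d$ on $\mathbb P^d$ such that the pullback $H$ of the hyperplane at infinity has $v(H)=0$.*

*Then there are algebraically independent $g_1,\dots,g_d\in\mathbb C[x_1,\dots,x_d]$ of degree at most*
$$k=V^{4d(d-1)}$$
*such that the restriction of $v$ to $\mathbb C(g_1,\dots,g_d)$ is monomial in the $g_i$.*

*Proof.* **Step 1: initial forms.** Define a valuation on $K(z)$ by
$$\tilde v\Big(\sum f_iz^i\Big)=\min_i\big(v(f_i)+i\big).$$
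It is the divisorial valuation obtained by blowing up $E\times\{0\}$. For $f\in K^*$, put $\tilde f=z^{-v(f)}f$, and let $\operatorname{in}(f)$ be its class in the residue field of $\tilde v$.

Let $S_j$ be the space of polynomials in $x$ of degree at most $j$. Let $R_j$ be the span of $\operatorname{in}(f)$ for nonzero $f\in S_j$. It is the associated graded space of $S_j$ for $v$. Hence
$$\dim R_j=\binom{j+d}{d},\qquad R_iR_j\subset R_{i+j}.$$
The $R_j$ together generate the residue field of $\tilde v|_{\mathbb C(x)(z)}$. Since $K/\mathbb C(x)$ is finite, $\mathbb C(R_l)$ has transcendence degree $d$ for large $l$.

If $\operatorname{in}(g_1),\dots,\operatorname{in}(g_d)$ are algebraically independent, then so are the $g_i$, and $v$ is monomial in them. It therefore suffices to show that $\mathbb C(R_k)$ has transcendence degree $d$.

**Step 2: a degeneration.** Choose a multiple $l$ of $k$ such that $\mathbb C(R_l)$ has transcendence degree $d$ and $l\Gamma=lH+\operatorname{div}\gamma$ for some $\gamma\in K^*$. No bound on $l$ is needed. Let $\Lambda\subset K(z)$ be the span of $S_l$, of $\tilde\gamma$, and of finitely many $\tilde f$ with $f\in S_l$ whose residues span $R_l$.

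Take a projective birational morphism $\mathcal Y\to F\times\mathbb A^1$, with $\mathcal Y$ smooth, such that $\tilde v=\operatorname{ord}_Z$ for a prime divisor $Z\subset\mathcal Y$. We also require that $\Lambda$ generates $\mathcal O(l\mathcal H)$, where $l\mathcal H$ is its polar divisor. We omit pullback symbols.

The divisor $\mathcal H$ is semiample and equals $H$ over $z\ne0$. Since $\tilde v\ge0$ on $\Lambda$ and $1\in\Lambda$, we have $\tilde v(\mathcal H)=0$. Put $M=\mathcal H|_Z$. Then $R_l\subset H^0(lM)$, so $M$ is nef and big. Taking powers shows that
$$R_j\subset H^0(jM)\qquad\text{whenever } j\mid l. \tag{2.1}$$

Fix a nonzero rational top form $\theta$ on $F$ and put $L=-\operatorname{div}\theta-B$. Then $L$ is semiample and $A_B(w)=A_\theta(w)+w(L)$. On $\mathcal Y$ define
$$\mathcal L=L-v(L)\operatorname{div}z,\qquad \Theta=z^{-A_\theta(v)}\,\theta\wedge\frac{dz}z.$$
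Then $\tilde v(\mathcal L)=0$, and $\Theta$ has a simple pole along $Z$. After further blow-ups, the union of $Z$ and the supports of $\mathcal L$, $\mathcal H$ and $\operatorname{div}\Theta$ is snc. The divisor
$$N=(\mathcal L+\mathcal H)|_Z$$
is nef and big on the smooth projective $d$-fold $Z$.

**Step 3: $\Omega(N)\ne0$.** Put $a=A_B(v)=c\,v(\Gamma)>0$ and $F_0=\{z=0\}\subset F\times\mathbb A^1$. The pair $(\mathcal Y,-\operatorname{div}\Theta-\mathcal L)$ is the crepant pullback of $(F\times\mathbb A^1,B+(1+a)F_0)$.

Let $w$ be a divisorial valuation over $\mathcal Y$, and put $y=v(\Gamma)w(z)-w(\Gamma)$. Since $1,\tilde\gamma\in\Lambda$ and $H\ge0$, we have
$$w(\mathcal H)\ge\max(0,y)\ge cy.$$
The last inequality is strict unless $y=0$. Therefore
$$A_\Theta(w)+w(\mathcal L+\mathcal H)\ \ge\ A_{B+F_0}(w)-a\,w(z)+cy\ =\ A_{B+c\Gamma+F_0}(w)\ \ge\ 0.$$

Suppose the left side is zero. Then $w$ is an lc place of $(F\times\mathbb A^1,B+c\Gamma+F_0)$. Since $E$ is the only lc place on $F$, the valuation $w$ is monomial in $E\times\mathbb A^1$ and $\{z=0\}$. The condition $y=0$ makes the two weights equal, so $w$ is proportional to $\tilde v$.

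Hence every component of $-\operatorname{div}\Theta-\mathcal L-\mathcal H$ other than $Z$ has coefficient less than $1$. By adjunction, $0\neq\operatorname{Res}_Z\Theta\in\Omega(N)$.

**Step 4: an upper bound.** For an integer $j\ge1$, the divisor $\mathcal L+j\mathcal H$ is nef and big over $\mathbb A^1$. Relative Kawamata–Viehweg vanishing gives a surjection
$$H^0\big(\mathcal Y,K_{\mathcal Y}+Z+\lceil\mathcal L+j\mathcal H\rceil\big)\longrightarrow\Omega\big(N+(j-1)M\big).$$
The source is a free $\mathbb C[z]$-module of rank
$$\dim\Omega(L+jH)=h^0(F,\lceil B^-\rceil+jH).$$
Since $z$ kills the target, this rank bounds the dimension of the target.

On the Stein factorization of $\varphi$, the pushforward of $\lceil B^-\rceil$ is contained in the pullback of a hypersurface of degree at most $V$. Thus
$$h^0(\lceil B^-\rceil+jH)\le h^0((V+j)H)\le V(V+j)^d+d.$$
Here we used the standard bound $h^0(D)\le D^d+d$ for a free and big integral divisor $D$. Since $V\ge d+2$, it follows that for $j\geq 1$
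$$\dim\Omega\big(N+(d+1)jM\big)\le V(2Vj)^d+d\le V^{2d+1}j^d. \tag{2.2}$$

**Step 5: growth of the transcendence degree.** Put $q=V^{4d}$, so that $k=q^{d-1}$. Let $j=q^i$ with $0\le i\le d-2$. Suppose that $\mathbb C(R_j)$ and $\mathbb C(R_{qj})$ have the same transcendence degree $r<d$. By (2.1) and Step 3, Lemma 2.2 applies with $jM$ in place of $M$. Together with (2.2) it gives
$$\frac{(qj)^d}{d!}\le\dim R_{qj}\le(qd)^{d-1}V^{2d+1}j^d.$$
Then $q\le d!\,d^{d-1}V^{2d+1}\le V^{4d-1}$, which is false.

So the transcendence degree increases strictly along $R_1,R_q,\dots,R_{q^{d-1}}$ until it reaches $d$. It is at least $1$ for $R_1$, since $\dim R_1\ge2$. Hence it equals $d$ for $R_k$. ∎

### Diophantine approximation

Let $g_1,\dots,g_d\in S_k$ be algebraically independent. For $u\in\mathbb Q^d$, let $\nu_u$ be the monomial valuation of $\mathbb C(g)$ with weights $u$. It has finitely many extensions to $K$. They are divisorial if $u\ne0$ and trivial if $u=0$. We write $\|\cdot\|$ for the maximum norm.

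**Lemma 2.4.** *Let $D$ be a semiample divisor on $F$, and let $u,u'\in\mathbb Q^d$. For every extension $w$ of $\nu_u$ there is an extension $w'$ of $\nu_{u'}$ with*
$$|w(D)-w'(D)|\le2d\,k^{d-1}\deg(D^+)\,\|u-u'\|.$$

*Proof.* Take $l$ with $lD$ integral and free. Choose $C\in|lD|$ containing the centre of no extension of $\nu_u$ or $\nu_{u'}$, and write $lD-C=\operatorname{div}f$. Each such extension takes the same value on $f$ as on $lD$. The zero divisor of $f$ has degree at most $l\deg D^+$.

Let $\sum_i a_i(g)f^i=0$ be the irreducible polynomial relation between $g_1,\dots,g_d$ and $f$. If it involves $g_s$, its degree in $g_s$ is at most
$$[K:\mathbb C(f,\ g_j:j\ne s)]\le k^{d-1}\,l\deg D^+=:\beta.$$
To see this inequality, resolve the $d$ functions as maps to $\mathbb P^1$. The field degree is the intersection number of their nef fibre classes. The fibre class of each $g_j$ is at most $kH$.

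It follows that $|\nu_u(a_i)-\nu_{u'}(a_i)|\le d\beta\|u-u'\|$ whenever $a_i\neq0$. So the two Newton polygons of the relation differ in height by at most this amount. Their slopes on any unit interval differ by at most $2d\beta\|u-u'\|$. The values of $f$ under the extensions of a valuation are exactly the negatives of the slopes of its Newton polygon. Divide by $l$. ∎

*Proof of Theorem B(a).* Suppose that $c=\operatorname{lct}(F,B;\Gamma)<\epsilon^dV^{-8d^4}$.

We may assume that $(F,B+c\Gamma)$ has exactly one lc place. This is the usual tie-breaking. On a log resolution write $H\sim_{\mathbb Q}A+C$, with $A$ a general effective ample divisor and $C\geq0$. Replace $\Gamma$ by $(1-\eta)\Gamma+\eta(A+C)$, where $\eta$ is small and the coefficients of $C$ are perturbed generically.

Take $v,g_i,k$ as in Proposition 2.3. Put
$$\theta=\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_d}{g_d},\qquad L=-\operatorname{div}\theta-B.$$
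If $w$ extends a nontrivial $\nu_u$, then $A_\theta(w)=0$, so $A_B(w)=w(L)$. The poles of $\theta$ are simple and lie on $H$ and on the zeros of the $g_i$. Hence
$$\deg L^+\le(dk+1)V+V\le kV^2.$$
Put $\rho=k^dV^4\le V^{4d^3}$. Since $V^2\ge8d$, the constants in Lemma 2.4 for $D=L$ and $D=\Gamma$ are at most $\rho/4$. Also $[K:\mathbb C(g)]\le k^dV\le\rho/4$.

Rescale $v$ to a valuation $w$ extending $\nu_\xi$ with $\|\xi\|=1$. Lemma 2.4 with $u'=0$ gives $w(\Gamma)\le\rho/4$.

Put $Q=\lceil\rho^2/(8\epsilon)\rceil\le\rho^2/\epsilon$. One coordinate of $\xi$ is $\pm1$. By Dirichlet's theorem there are an integer $1\le p\le Q^{d-1}$ and a nonzero $u'\in\mathbb Z^d$ with $\|p\xi-u'\|\le1/Q$. Lemma 2.4 gives an extension $w'$ of $\nu_{u'}$ with
$$A_B(w')\le pA_B(w)+\frac{\rho}{4Q}\le pA_B(w)+\frac{2\epsilon}\rho.$$
Since $\nu_{u'}$ is integer-valued, $w'=\lambda\operatorname{ord}_{E'}$ with $\lambda\ge1/[K:\mathbb C(g)]\ge4/\rho$. As $(F,B)$ is $\epsilon$-lc, this gives $A_B(w')\ge4\epsilon/\rho$. Therefore $A_B(w)\ge2\epsilon/(\rho Q^{d-1})$, and
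$$c=\frac{A_B(w)}{w(\Gamma)}\ge\frac{8\epsilon}{\rho^2Q^{d-1}}\ge\Big(\frac\epsilon{\rho^2}\Big)^d\ge\epsilon^dV^{-8d^4}.$$
This is a contradiction. ∎

*Proof of Theorem B(b).* Choose an effective $C\sim_{\mathbb Q}-(K_F+B)$ and put $D=B-B_\varphi+C\sim_{\mathbb Q}(d+1)H$. The ramification divisor $-B_\varphi$ is effective, so $D^-\le B^-$. Hence $\deg D^+\le(d+2)V\le V^2$.

By Lemma 2.1, $B-B_\varphi\le\varphi^*\varphi_*D^+\sim_{\mathbb Q}(\deg D^+)H$. Part (a) now gives
$$A_{B_\varphi}(w)=A_B(w)+w(B-B_\varphi)\le\big(1+\epsilon^{-d}V^{8d^4+2}\big)A_B(w)<\epsilon^{-d}V^{11d^4}A_B(w).\qquad∎$$

## 3. Covering families of bounded degree

From now on $X$ is an $\epsilon$-lc Fano $n$-fold. Let $m=m(X)$ be the least positive integer such that $|-mK_X|$ is birational. Fix $P\in|-mK_X|$, and note that $P^n\ge1$.

Let $1\le d\le n$, and let $b\ge2n/\epsilon$ be an integer. In this section we assume that the $d$-dimensional subvarieties $G$ with $P^d\cdot G\le b$ have dense union in $X$.

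These subvarieties form a bounded family. Choose a dominating component of the Chow variety and cut it by general hyperplanes. This gives a smooth variety $T$ of dimension $n-d$ and a subvariety $\mathcal G\subset T\times X$ dominating $X$. Its fibres $G_\tau$ are distinct subvarieties of dimension $d$ and degree at most $b$. If $d=n$, then $T$ is a point.

Take a smooth projective model $Y$ of $\mathcal G$, with generically finite morphism $e:Y\to X$. Write $K_Y+B=e^*K_X$. By the ramification formula, the coefficients of $B$ are at most $1-\epsilon$. After blowing up $Y$ and shrinking $T$, we may assume the following.

* An open set $U\subset Y$ is projective and birational over $\mathcal G$. The map $\pi:U\to T$ is smooth, and its fibres $F_\tau$ are birational to the $G_\tau$.
* $e^*|P|=|H|+Z$, with $|H|$ free and $Z$ an effective $\mathbb Q$-divisor.
* General sections $s_0,\dots,s_d$ of $P$ define a morphism $\varphi:U\to\mathbb P^d\times T$, generically finite on every fibre. Write $K_U+B_\varphi=\varphi^*K_{\mathbb P^d\times T}$.
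* The union of the supports of $B$, $B_\varphi$ and $e^*P$ in $U$ is snc relative to $T$.

Let $F$ be a general fibre of $\pi$. Put $G=e(F)$ and $B_F=B|_F$. Then $-(K_F+B_F)=-e^*K_X|_F$ is semiample. Degrees on $F$ are taken with respect to $H$.

**Lemma 3.1.** *We have $H^d\cdot F\le b$ and $\deg\lceil B_F^-\rceil\le(n+1)b^2$.*

*Proof.* On $F$, the divisors $H$ and $e^*P$ are nef and $e^*P-H$ is effective. So $H^d\le\deg e^*P\le b$, and $\deg Z\le b$.

The system $|H|$ maps $F$ birationally onto a projective variety $G'$ of degree at most $b$. The $\varphi$-preimage in $F$ of a general line is birational to a curve of degree at most $b$. Its genus is therefore at most $(b-1)(b-2)/2$. By Hurwitz's formula, the ramification divisor $R_\varphi=-B_\varphi|_F$ has degree at most $b^2$.

At a smooth point, $G'$ is cut out by forms of degree $b$, as one sees using cones over general projections. So there are $\sigma_1,\dots,\sigma_{n-d}\in H^0(X,bP)$ that vanish on $G$ and have independent differentials at its general point. Let $\tau_1,\dots,\tau_{n-d}$ be local coordinates on $T$ centred at $\pi(F)$. Put
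$$R=\operatorname{div}\big(\det(\partial\sigma_i/\partial\tau_j)|_F\big)+(n-d)b\,e^*P|_F.$$
The $\sigma_i$ are sections of $\lfloor b\,e^*P\rfloor$ vanishing on $F$, so $R\ge0$. Also $\deg R\le(n-d)b^2$. If $d=n$, then $R=0$.

Let $S$ be a component of $B_F$ with $\deg S>0$, and let $1-a$ be its coefficient. We claim that
$$\lceil a-1\rceil\le\operatorname{ord}_S(R_\varphi+R+dZ). \tag{3.1}$$
Summing over $S$ then gives $\deg\lceil B_F^-\rceil\le b^2+(n-d)b^2+db\le(n+1)b^2$.

Choose analytic coordinates $y_1,\dots,y_d,\tau_1,\dots,\tau_{n-d}$ on $U$ at a general point $o\in S$, with $\{y_1=0\}$ the component of $B$ through $S$. Let $\widetilde X$ be the index-one cover of $X$ near $e(o)$. Let $r$ be its degree and $\omega$ a generator of its canonical sheaf. After adjoining $y_1^{1/r}$, the map $e$ lifts locally to $\widetilde X$, and
$$\omega=(\text{unit})\cdot y_1^{a-1}\,dy\wedge d\tau.$$
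A section $s$ of $-jK_X$ gives a regular function $\bar s=s\omega^j$ on $\widetilde X$.

Let $h_1,\dots,h_d$ be local regular functions on $\widetilde X$. Since $\widetilde X$ is normal, the form
$$dh_1\wedge\dots\wedge dh_d\wedge d\bar\sigma_1\wedge\dots\wedge d\bar\sigma_{n-d}$$
is a regular multiple of $\omega$. The $\bar\sigma_i$ vanish on $\{\tau=0\}$, so the Jacobian matrix of these $n$ functions is block triangular there. The determinant $\det(\partial\bar\sigma_i/\partial\tau_j)|_F$ is a local equation of $R$. Hence
$$a-1\le\operatorname{ord}_SR+\operatorname{ord}_S\big(dh_1\wedge\dots\wedge dh_d|_F\big). \tag{3.2}$$

Write $\bar s_i=y_1^\beta u_i$, where $\beta=\operatorname{ord}_SZ$ and $\varphi|_F=[u_0:\dots:u_d]$. We may assume that $u_0(o)\ne0$.

If $\beta=0$, then $\bar s_0$ is a unit. Take $h_i=\bar s_i/\bar s_0$. The right side of (3.2) is then $\operatorname{ord}_S(R+R_\varphi)$. This is an integer, because $e^*P$ has integral coefficient along $S$. So (3.1) holds.

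If $\beta>0$, we use that $\dim\varphi(S)=d-1$. After renumbering, $u_1/u_0,\dots,u_{d-1}/u_0$ are algebraically independent on $S$. Take $h_i=\bar s_{i-1}$. Then
$$dh_1\wedge\dots\wedge dh_d=\bar s_0^{\,d}\,\frac{d\bar s_0}{\bar s_0}\wedge d\frac{u_1}{u_0}\wedge\dots\wedge d\frac{u_{d-1}}{u_0}$$
has order $d\beta-1$ along $S$. So $a\le\operatorname{ord}_S(R+dZ)$, and (3.1) holds again. ∎

Define
$$t(b)=b^{-35n^4}.$$

**Proposition 3.2.** *Let $D\sim_{\mathbb Q}tP$ be effective, with $0<t\le t(b)$. Then $\operatorname{Nklt}(U,B+e^*D)$ is a union of fibres of $\pi$. If $d=n$, then $(X,D)$ is klt.*

*Proof.* By Lemma 3.1, Theorem B applies to $(F,B_F)$ with $V=b^3$. Put $\delta=b^{-34n^4}$. Then $tb\le\delta\le\epsilon^dV^{-11d^4}$. Write
$$B=(1-\delta)B_1+\delta B_\varphi$$
on $U$. The divisor $B_1$ has relatively snc support. By Theorem B(b), its coefficients are less than $1$.

Flatten the horizontal components of $e^*D$ by a projective birational morphism $\mu:T'\to T$ with $T'$ smooth. Let $\pi':U'=U\times_TT'\to T'$. We keep the names $B,B_1,B_\varphi,\varphi$ after this base change. Since $\pi'$ is smooth with irreducible fibres, every vertical divisor is a pullback from $T'$. So the crepant pullback of $B+e^*D$ has the form
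$$B+D'+\pi'^*C,$$
where $D'\ge0$ contains no fibre. Blowing up $T'$ further, we may assume that $\Sigma=\operatorname{Supp}C$ is snc.

On each fibre, $D'$ is nef of degree at most $tb\le\delta$. By Lemma 2.1, $D'\le\varphi^*\bar D$, where $\bar D=\varphi_*D'$. The divisor $\bar D$ contains no fibre of $\mathbb P^d\times T'\to T'$.

On each such fibre, $\bar D/\delta$ is effective of degree at most $1$, hence lc. By inversion of adjunction, $(\mathbb P^d\times T',\ \bar D/\delta+\mathbb P^d\times\Sigma)$ is lc. Pulling back by $\varphi$ shows that
$$(U',\ B_\varphi+D'/\delta+\pi'^*\Sigma)$$
is lc.

The pair $(U',B_1+\pi'^*\Sigma)$ is lc and $(U',B_1)$ is klt. Taking convex combinations, $(U',B+D'+\pi'^*\Sigma)$ is lc and $(U',B+D')$ is klt. Hence $(U',B+D'+\lambda\pi'^*\Sigma)$ is klt for every $\lambda<1$. It follows that
$$\operatorname{Nklt}(U',B+D'+\pi'^*C)=\pi'^{-1}(C^{\ge1}),$$
where $C^{\geq 1}$ is the union of the components of $C$ with coefficient at least $1$. The image of this set in $U$ is $\pi^{-1}(\mu(C^{\ge1}))$. If $T$ is a point, it is empty. ∎

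## 4. From covering families to fibrations

We first record two standard arguments in the form we need. The first is the Angehrn–Siu induction, stopped at dimension $d$.

**Lemma 4.1.** *Let $0\le d<n$, and let $\lambda>0$ be rational. Let $x\ne y$ be smooth points of $X$. Suppose that $P^k\cdot W>\lambda^k$ for every subvariety $W$ of dimension $k>d$ through $x$ or $y$.*

*Then there is an effective $D\sim_{\mathbb Q}tP$, with $t\le3n^2/\lambda$, such that $x,y\in\operatorname{Nklt}(X,D)$. Moreover, near one of the two points, $\operatorname{Nklt}(X,D)$ coincides with an irreducible subvariety of dimension at most $d$.*

*Proof.* We count $X$ itself as an lc centre. We use the cutting step of [AS]; see also [K2, §6] and [La, §10.4]:

> Let $W$ be a $k$-dimensional lc centre of $(X,D)$, with $k>0$, and let $A$ be ample with $A^k\cdot W>2k^k$. Given at most two points of $W$ at which $X$ is smooth, there is an effective $\Gamma\sim_{\mathbb Q}A$, not containing $W$, such that $(X,D+\Gamma)$ is not lc at those points.

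(One imposes multiplicity greater than $k$ at two general points of $W$, lifts to $X$, and specializes the points using semicontinuity.)

We construct pairs $(D,W)$ with the following property, up to interchanging $x$ and $y$. The pair $(X,D)$ is lc at $x$, with minimal lc centre $W$ at $x$, and either

* (i) it is not lc at $y$, or
* (ii) it is lc at $y$ with the same minimal lc centre $W$.

Start with $(0,X)$. If $k=\dim W>d$, apply the cutting step with $A=(2k/\lambda)P$, at $x$ in case (i) and at both points in case (ii). Let $s<1$ be the lc threshold of $\Gamma$ with respect to $(X,D)$ at $x$. In case (ii), name the points so that the threshold at $y$ is at most $s$.

Replace $D$ by $D+s\Gamma$. The new minimal lc centre $W_x$ at $x$ lies in $W\cap\operatorname{Supp}\Gamma$. If the new pair is not lc at $y$, we are in case (i). Otherwise the two thresholds were equal, and the minimal centre $W_y$ at $y$ is also a proper subvariety of $W$.

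If $W_x=W_y$, we are in case (ii). If not, minimality lets us assume that $x\notin W_y$. Adding a very small multiple of a member of $|P|_{\mathbb Q}$ that contains $W_y$ but not $x$ puts us in case (i).

Thus $\dim W$ drops at each step, and we reach $\dim W\le d$. Let $\Gamma_W$ be a general member of a high multiple of $P$ containing $W$. Replace $D$ by $(1-\eta)D+\eta'\Gamma_W$, with $0<\eta\ll\eta'\ll1$. By Bertini's theorem the non-klt locus equals $W$ near $x$, and it still contains $y$.

The total multiple of $P$ used is at most $n(n+1)/\lambda$, plus an arbitrarily small amount. ∎

**Lemma 4.2.** *Let $M$ be a $\mathbb Q$-Cartier Weil divisor on $X$. Suppose that for all $x\ne y$ in a dense smooth open set there is $D\ge0$ with $M-D$ ample, such that $\operatorname{Nklt}(X,D)$ contains both points and has one of them as an isolated point. Then $|K_X+M|$ is birational.*

*Proof.* Let $f:X'\to X$ be a log resolution. The subsheaf
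$$f_*\mathcal O_{X'}\big(K_{X'}+\lceil f^*(M-D)\rceil\big)\subset\mathcal O_X(K_X+M)$$
has $H^1=0$ by Kawamata–Viehweg vanishing. On the smooth locus it equals $\mathcal J(D)\otimes\mathcal O_X(K_X+M)$. Hence some section of $K_X+M$ is nonzero at the isolated point and zero at the other point. So the associated map is injective on a dense open set. ∎

Put $\kappa=37n^5$.

**Proposition 4.3.** *Let $b_0\ge2n/\epsilon$ be an integer, and put $b_i=b_0^{\kappa^i}$. Let $d\in\{0,\dots,n\}$ be the largest integer such that the $d$-dimensional subvarieties of $P$-degree at most $b_d$ have dense union in $X$. Then:*

1. *$d\ge1$.*
2. *If $d<n$, there is an $\epsilon$-lc Fano $d$-fold $G\subset X$ with $K_G=K_X|_G$ and $P^d\cdot G\le b_d$.*
3. *If $d=n$, then $P^n\le b_n$ and $\alpha(X)\ge m\,t(b_n)$.*
4. *If $b_0\ge m$, then $d=n$.*

*Proof.* Part (3) follows from the definition of $d$ and Proposition 3.2. Assume from now on that $d<n$.

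Put $\lambda=b_d^{37n^4}$. Then $\lambda^k\le b_{d+1}\le b_k$ for $d<k\le n$, and $3n^2/\lambda\le t(b_d)$. By maximality of $d$, Lemma 4.1 applies to all pairs $x\ne y$ in some dense smooth open set $X_0$. It gives divisors
$$D_{x,y}\sim_{\mathbb Q}tP,\qquad t\le t(b_d)<1.$$

If $d=0$, Lemma 4.2 shows that $|K_X+P|=|-(m-1)K_X|$ is birational. This is absurd if $m=1$, and contradicts the minimality of $m$ otherwise. This proves (1).

Now apply Section 3 with $b=b_d$. Shrink $X_0$ so that $e^{-1}(X_0)$ lies in $U$, is finite étale over $X_0$, and maps isomorphically onto the preimage of $X_0$ in $\mathcal G$.

For $x\neq y$ in $X_0$, put
$$\mathcal N=\operatorname{Nklt}(Y,B+e^*D_{x,y}).$$
This set contains every point over $x$ or $y$. By Proposition 3.2, it contains the fibres of $\pi$ through those points. Hence every $G_\tau$ through $x$ or $y$ lies in $\operatorname{Nklt}(X,D_{x,y})$. Near one of the two points this locus is irreducible of dimension at most $d$, so only one $G_\tau$ passes through that point. Therefore $e$ is birational.

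Let $T_0=\pi(e^{-1}X_0)$, which is open in $T$. For $\tau\ne\tau'$ in $T_0$, choose $x\in G_\tau\cap X_0$ and $y\in G_{\tau'}\cap X_0$. Then $\mathcal N\cap U$ is the preimage of a closed subset of $T$ containing $\tau$ and $\tau'$. By the dimension statement in Lemma 4.1, one of them, say $\tau$, is an isolated point of this subset. Thus
$$F_\tau\text{ is a connected component of }\mathcal N,\qquad F_{\tau'}\subset\mathcal N\setminus F_\tau. \tag{4.1}$$

Since $e$ is birational, the Shokurov–Kollár connectedness theorem [KM, Theorem 5.48] shows that the fibres of $\mathcal N\to X$ are connected. By (4.1), $G_\tau\cap G_{\tau'}=\emptyset$.

So $\mathcal G|_{T_0}\to X$ is injective and birational. By Zariski's main theorem it is an open immersion. The $G_\tau$ are therefore the fibres of a projective morphism from an open subset of $X$ to $T_0$. A general fibre $G$ is $\epsilon$-lc and has $K_G=K_X|_G$. This proves (2).

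Finally, suppose that $b_0\ge m$. Then $tm<1$, so $-(K_X+D_{x,y})$ is ample. By Nadel vanishing, $\operatorname{Nklt}(X,D_{x,y})$ is connected. The proper surjection $\mathcal N\to\operatorname{Nklt}(X,D_{x,y})$ has connected fibres, so $\mathcal N$ is connected. This contradicts (4.1), and proves (4). ∎

## 5. Proof of Theorem A

### Local indices and non-vanishing

Xu and Zhuang [XZ, Theorem 1.5] prove the following. At any point of a klt Fano $n$-fold, the local fundamental group of the smooth locus has order at most
$$\frac{(n+1)^n}{\delta(X)^n(-K_X)^n}.$$
Here $\delta(X)$ is the stability threshold, and $\delta(X)\ge\alpha(X)$ [BJ]. By taking index-one covers, the same number bounds the local Cartier index of every $\mathbb Q$-Cartier Weil divisor.

**Lemma 5.1.** *Let $A$ be an ample $\mathbb Q$-Cartier Weil divisor on $X$, with Cartier index at most an integer $I$ at every point. Then $|jA|\ne\emptyset$ for some $1\le j\le(n+1)I^2$.*

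*Proof.* Let $\mathcal A=\bigoplus_{j\in\mathbb Z}\mathcal O_X(jA)$, a sheaf of noetherian graded algebras. For a finitely generated graded $\mathcal A$-module $\mathcal M$, put $\chi_{\mathcal M}(j)=\chi(X,\mathcal M_j)$. Let $\sigma$ be the shift operator on sequences, and put
$$\Pi=\prod_{r=1}^I(\sigma^r-1).$$
We show by induction on $k$ that $\Pi^{k+1}\chi_{\mathcal M}=0$ whenever $\dim\operatorname{Supp}\mathcal M\le k$. The case $k=-1$ is trivial.

By additivity we may assume that the support $W$ is irreducible. For some $r\le I$, the divisor $rA$ is trivial on an open set $X'$ meeting $W$. This gives an isomorphism of graded modules $\mathcal M\cong\mathcal M(r)$ over $X'$.

Let $\mathcal M'\subset\mathcal M\oplus\mathcal M(r)$ consist of the sections whose restriction to $X'$ lies in the graph of this isomorphism. Both projections from $\mathcal M'$ have kernel and cokernel supported in $W\setminus X'$. So $(\sigma^r-1)\chi_{\mathcal M}$ is an integral combination of sequences coming from modules with smaller-dimensional support. This completes the induction.

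Thus $\chi(\mathcal O_X(jA))$ satisfies a linear recurrence of order at most $(n+1)I^2$, with constant coefficient $\pm1$. For $j\ge0$ it equals $h^0(jA)$, by Kawamata–Viehweg vanishing. Its value at $j=0$ is $1$, so it cannot vanish for all $1\le j\le(n+1)I^2$. ∎

**Corollary 5.2.** *Suppose that $\alpha(X)\ge m\,t(b)$ for an integer $b\ge2n$. Then every $\mathbb Q$-Cartier Weil divisor has local index at most $b^{36n^5}$. If $-K_X\sim_{\mathbb Q}qA$ with $q>0$ and $A$ a Weil divisor, then $qm\le b^{3\kappa}$. In particular, $m\le b^{3\kappa}$.*

*Proof.* Since $m^n(-K_X)^n\ge1$, the Xu–Zhuang bound is at most
$$\big((n+1)/t(b)\big)^n\le b^{36n^5}=:I.$$
By Lemma 5.1, $|jA|$ has a member for some $1\le j\le(n+1)I^2$. This member is a nonzero integral divisor, so its lc threshold is at most $1$. Hence $\alpha(X)\le j/q$, and
$$qm\le(n+1)I^2/t(b)\le b^{108n^5}\le b^{3\kappa}.\qquad∎$$

### The birationality index

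Put $a=\lceil2n/\epsilon\rceil$ and $M_n=a^{3\kappa^{n+1}}$, where $a$ and $\kappa$ depend on $n$. We prove by induction on $n$ that
$$m(X)\le M_n. \tag{5.1}$$
Apply Proposition 4.3 with $b_0=a$. Then $1\le d\le n$.

If $d=n$, which is automatic when $n=1$, then Proposition 4.3(3) and Corollary 5.2 give $m\le b_n^{3\kappa}=M_n$.

If $d<n$, take $G$ as in Proposition 4.3(2). By induction, $(-K_G)^d\ge m(G)^{-d}\ge M_d^{-d}$. On the other hand, $m^d(-K_G)^d=P^d\cdot G\le b_d$. Therefore
$$m\le M_d\,b_d\le a^{3\kappa^n+\kappa^n}\le M_n.$$
This proves (5.1).

### Conclusion

Apply Proposition 4.3 again, now with $b_0=M_n\ge m$. By part (4), $d=n$. Put $b=b_n=a^{3\kappa^{2n+1}}$. By part (3),
$$b^{-n}\le m^{-n}\le(-K_X)^n\le b,\qquad\alpha(X)\ge m\,b^{-35n^4}.$$
By Corollary 5.2, the local indices and the Fano index are at most $b^{3\kappa}$.

Since $a\le(2/\epsilon)^{2n}$ and $18n\le\kappa\le(3n)^5$, we have
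$$b^{3\kappa}=a^{9\kappa^{2n+2}}\le(2/\epsilon)^{\kappa^{2n+3}}\le\mathsf N.$$
This proves parts (1), (3), (4) and (5) of Theorem A.

For (2), take $x\ne y$ in a smooth open set on which $|P|$ is an embedding. Let $D$ be $\frac n{n+1}$ times the sum of $n+1$ general members of $|P|$ through $x$ and $n+1$ general members through $y$. Then $D\sim_{\mathbb Q}2nP$, and $x,y$ are isolated non-klt points of $(X,D)$. By Lemma 4.2, $|-jK_X|$ is birational for all $j\ge2nm$. Finally, $2nm\le b^2\le\mathsf N$.

For (6), the divisor $A=-\mathsf N!\,K_X$ is Cartier by (4). By Kollár's effective base point freeness theorem [K1], $A'=2(n+2)!(n+1)A$ is free. By Kawamata–Viehweg vanishing, $nA'$ is $0$-regular with respect to $A'$. So $(n+1)A'$ is very ample [La, Example 1.8.22]. ∎
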